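\documentclass[12pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\f}{\mathcal{F}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\q}{/\!/}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title{Positively curved Killing foliations below the maximal defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
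We prove that a transversely orientable Killing foliation of a compact manifold, with codimension $q$ and positive transverse curvature, has the basic cohomology ring of a sphere or of a complex or quaternionic projective space as soon as its defect is at least $q/7+91$ or $q/5+11$. A classification was previously available at the maximal defect $\lfloor(q+1)/2\rfloor$. The result comes from a theorem on orbifolds which is new for manifolds too, where it lowers the slope $1/6$ of Wilking's symmetry rank bound, for rational cohomology. We also show that a defect of $\log_2q+7$ already forces the basic Euler characteristic to be that of one of these spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{defect} $d=\dim(\overline{\f})-\dim(\f)$ of a Killing foliation $\f$ counts the commuting transverse Killing fields that sweep out the leaf closures, so it plays the part of the symmetry rank of a Riemannian manifold. K.~Grove and C.~Searle classified the positively curved manifolds of maximal symmetry rank \cite{GS}, and J.~Harvey and C.~Searle did the same for Alexandrov spaces and orbifolds \cite{HS}. From this, F.~Caramello and D.~T\"oben deduced a transverse version \cite[Theorem A]{CT}. If $\f$ is a transversely orientable, positively curved Killing foliation of codimension $q$ on a compact manifold, then $d\leq\lfloor(q+1)/2\rfloor$. In the case of equality, $\f$ is approximated by closed foliations whose leaf spaces are homeomorphic to finite quotients of spheres or of weighted complex projective spaces. The orbifold classification has since been refined to a smooth one by J.~Nienhaus and D.~Wulle \cite{NW1}, still at the maximal rank. Our main result determines the cohomology down to about two sevenths of that rank.

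\begin{thmx}\label{thmA}
Let $\f$ be a $q$-codimensional, transversely orientable Killing foliation of a compact connected manifold $M$, with $\sec_\f>0$. If
$$\dim(\overline{\f})-\dim(\f)\geq\min\left\{\frac{q}{5}+11,\ \frac{q}{7}+91\right\},$$
then the basic cohomology ring $H_B^*(\f)$ is isomorphic to the real cohomology ring of $\Sp^q$, $\CP^{q/2}$ or $\HP^{q/4}$. Moreover, there are closed Riemannian foliations $\g$ arbitrarily close to $\f$ with $H^*(M/\g;\R)\cong H_B^*(\f)$.
\end{thmx}

The hypothesis admits non-maximal defects for all $q\geq39$. All three rings occur, as one sees by suspending a generic element of a maximal torus of isometries of the model. We obtain Theorem \ref{thmA} by deforming $\f$ as in \cite{CT} and applying the following result to the leaf space.

\begin{thmx}\label{thmB}
Let $X$ be a compact, connected, oriented, $n$-dimensional Riemannian orbifold with positive sectional curvature. If its symmetry rank is at least $\min\{n/5+11,\ n/7+91\}$, then $X$ has the rational cohomology ring of $\Sp^n$, $\CP^{n/2}$ or $\HP^{n/4}$.
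\end{thmx}

For simply connected manifolds, B.~Wilking obtained a homotopy classification from rank $n/4+1$ when $n\geq10$. For $n\geq6000$ he obtained a cohomological one from rank $n/6+1$, whose list also contains $\Sp^2\times\HP^j$ and $\Sp^3\times\HP^j$ \cite{W}. To our knowledge these have remained the best bounds without further assumptions on the topology or on the isotropy groups. The bound in Theorem \ref{thmB} is smaller than the first for $n>200$ and smaller than the second throughout its range, and the two products do not appear. On the other hand, we do not recover Wilking's integral information.

For the Euler characteristic much less symmetry is enough. Let $\Sigma$ denote the union of the closed leaves of $\f$.

\begin{thmx}\label{thmC}
Let $\f$ be a $q$-codimensional, transversely orientable Killing foliation of a compact connected manifold, with $\sec_\f>0$ and defect at least $\log_2q+7$.
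\begin{enumerate}[(i)]
\item If $q$ is even, then $\chi_B(\f)$ is the Euler characteristic of $\Sp^q$, $\CP^{q/2}$ or $\HP^{q/4}$, and it equals $\dim H^*(\Sigma/\f;\R)$.
\item If $q$ is odd, then $\Sigma/\f$ is empty or a connected rational homology sphere.
\end{enumerate}
\end{thmx}

The same holds for orbifolds and manifolds (Corollary \ref{cor:general}). For manifolds of symmetry rank at least $\log_{4/3}n$, M.~Amann and L.~Kennard had shown that $\chi<2^{3(\log_2n)^2}$ \cite{AK}. Positivity of $\chi$ is known for much smaller tori: rank five suffices by work of L.~Kennard, M.~Wiemeler and B.~Wilking \cite{KWW}, rank four by \cite{N}, and rank three, also for orbifolds, by \cite{NW2}. The papers \cite{KWW,N,KWW2} recover the rational cohomology of a manifold from a torus of fixed rank, but they assume that odd Betti numbers vanish or restrict the isotropy groups.

The main step here is Theorem \ref{thm:structure}. Under the logarithmic bound it finds the cohomology of a sphere or projective space inside $H^*(X)$, and it shows that any further cohomology must begin by degree $(n-d+5)/2$, where $d$ is the rank. We then exclude these degrees with the linear programming bound for binary codes. The general plan is Wilking's \cite{W}: codes provide involutions, the connectedness lemma controls the low degrees, and the torus controls the degrees near the middle. We rely on the fixed point theorem of \cite{NW2}. Covering the fixed points by large fixed sets and applying Frankel's theorem is an idea from \cite{AK}, and our analysis of weights is modeled on \cite{KWW}.

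One would like to replace the hypothesis of Theorem \ref{thmA} by a constant bound on the defect, which would have to be at least $5$ because of the Cayley plane. We do not prove this. Remark \ref{rem:limit} explains why our method cannot give a sublinear bound.

\section{Preliminaries}

Cohomology has real coefficients unless stated otherwise, and $T$ is a torus with Lie algebra $\ft$. A space is \emph{standard} if it has the cohomology ring of a sphere, of some $\CP^j$ or of some $\HP^j$, with $j\geq0$. In the last two cases we call it \emph{projective}. Being standard over $\R$ and over $\mathbb{Q}$ are equivalent.

\subsection{Torus actions on orbifolds}

We need ineffective orbifolds, so we work with global quotients. An \emph{orbifold} $X=P\q G$ is a compact connected manifold $P$ with an almost free action of a compact connected Lie group $G$. A metric on $X$ is a transverse metric for the $G$-orbits. An action of $T$ on $X$ is an action on $P$ that commutes with $G$ and preserves this metric. An effective oriented Riemannian orbifold with an isometric torus action has this form, with $P$ its oriented frame bundle. Conversely, $P/G$ is always the underlying space of an effective orbifold. Immersions, embeddings and coverings of orbifolds are equivariant maps of the same kind between the manifolds $P$.

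The cohomology of $X$ is that of $P/G$, or equivalently of the Borel construction $P_G$. We call $X$ \emph{simply connected} if $P_G$ is. Such an $X$ is orientable. If $X$ is positively curved and $\dim X\geq2$, then $\pi_1(P_G)$ is finite by the Bonnet--Myers theorem. So the universal cover $\widetilde X$ is again an orbifold, and a finite cover of $T$ acts on it and commutes with the deck group.

Let $p\in P$ lie over $x\in X$. The tangent space of $X$ at $x$ is the normal space $V_p$ of the orbit $Gp$. It is a representation of the isotropy group $I_p\subset T\times G$. The projection $I_p\to T_x$ is onto with finite kernel, and this kernel contains all commutators. Hence the identity component $D_p$ of $I_p$ is a torus, it is central in $I_p$, and it covers $T_x^0$. At a fixed point the nonzero weights of $D_p$ are thus linear forms $\alpha$ on $\ft$. We write $T_\alpha$ for the subtorus with Lie algebra $\ker\alpha$.

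For a subtorus $S$, the components of $X^S$ are $T$-invariant, totally geodesic and of even codimension, and they are oriented if $X$ is. The \emph{kernel} of a $T$-invariant orbifold is the largest subtorus acting trivially on its underlying space. The action is \emph{almost effective} if the kernel is trivial. We say that $S$ \emph{acts with rank} $\rho$ if it meets the kernel in a subgroup of codimension $\rho$ in $S$. If $S$ fixes $x$, then $\rho$ is the dimension of the torus that $S$ induces in $\mathrm{SO}(V_p)$.

\begin{lemma}[Berger, Sugahara]\label{lem:berger}
If $X$ is positively curved of dimension $n$, then $T$ has an orbit of dimension at most one, and it has a fixed point if $n$ is even. In particular $T$ acts with rank at most $(n+1)/2$.
\end{lemma}

\begin{proof}
For $n$ even, Berger's argument at a minimum of the length of a Killing field takes place in a single chart, so it applies unchanged. In general, take $x$ with $\dim T_x$ maximal and let $W$ be the component of $X^{T_x^0}$ through $x$. A subtorus complementary to $T_x^0$ acts almost freely on $W$. If its rank were at least two, then $W$ or its quotient by a circle would contradict the even case. The rank bound follows from the representation $V_p$.
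\end{proof}

\subsection{Equivariant cohomology}

Let $R=H^*(BT)$, the ring of polynomials on $\ft$. For $v\in\ft\otimes\C$ let $T_v$ be the smallest subtorus whose complexified Lie algebra contains $v$, and put $X^v=X^{T_v}$. We use the following facts; see \cite{AP}, and \cite{M} for the integration formula on orbifolds.
\begin{enumerate}[(E1)]
\item The restriction $H_T^*(X)\to H_T^*(X^v)$ becomes an isomorphism after localizing at $v$. The rank of $H_T^*(X)$ is $\dim H^*(X^T)$, and $\chi(X^T)=\chi(X)$. If $H_T^*(X)$ is free, then restriction to $T_v$ and evaluation at $v$ give an algebra isomorphism $H_T^*(X)\otimes_R\C_v\cong H^*(X^v;\C)$.
\item If $X$ is oriented, integration is an $R$-linear map $\int_X\colon H_T^*(X)\to R$ of degree $-\dim X$. Suppose that $\omega$ vanishes on all components of $X^T$ except $F$, and that $\omega|_F=c[F]$, where $c\in R$ and $[F]$ is the top class. Then $\int_X\omega$ is a nonzero constant times $c/E$, where $E$ is the product of the weights normal to $F$.
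\item If $X$ is a cohomology sphere, then each $X^S$ is empty or a cohomology sphere, possibly $\Sp^0$. If moreover $X^T\neq\emptyset$, then $H_T^*(X)$ is free.
\end{enumerate}

\begin{lemma}\label{lem:proj}
Let $Y$ be an oriented projective orbifold and let $\xi\in H_T^*(Y)$ lift the generator of $H^*(Y)$. Let $F_0,\dots,F_l$ be the components of $Y^T$, let $m_i=\dim H^*(F_i)$, and let $a_i\in R$ be the value of $\xi$ at a point of $F_i$.
\begin{enumerate}[(i)]
\item For each $v$, the class $\xi$ generates $H^*(Y^v;\C)$. The components $F_i$ and $F_j$ lie in the same component of $Y^v$ if and only if $a_i(v)=a_j(v)$. In particular the $a_i$ are distinct.
\item We have $(\xi-a_0)^{m_0-1}|_{F_0}=c[F_0]$ with $0\neq c\in R$. The polynomial
$$\Delta(Y)=c\prod_{i\neq0}(a_0-a_i)^{m_i}$$
is a nonzero constant times the product $E(Y)$ of the weights normal to $F_0$.
\end{enumerate}
\end{lemma}

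\begin{proof}
The module $H_T^*(Y)$ is free on the first powers of $\xi$, so (i) follows from (E1). For generic $v$, the class $\xi-a_0$ generates the maximal ideal of $H^*(F_0;\C)$. Its last nonzero power therefore spans the socle, which is the top cohomology. This gives $c$. The class
\begin{equation}\label{eq:omega}
\omega=(\xi-a_0)^{m_0-1}\prod_{i\neq0}(\xi-a_i)^{m_i}
\end{equation}
vanishes on $F_i$ for $i\neq0$ and restricts to $\Delta(Y)[F_0]$ on $F_0$. Since $\sum m_i=\dim H^*(Y)$, it lifts a top class of $Y$, so $\int_Y\omega$ is a nonzero constant. Now apply (E2).
\end{proof}

\subsection{Deformations of Killing foliations}

The next statement collects \cite[Theorem B, Section 4.1 and Theorem 7.4]{CT}, which build on work of A.~Haefliger and \'E.~Salem \cite{HaS}.

\begin{theorem}[Caramello--T\"oben]\label{thm:deform}
Let $\f$ be a transversely orientable Killing foliation of a compact connected manifold $M$, of codimension $q$ and defect $d$, with $\sec_\f>0$. There are closed Riemannian foliations $\g$ arbitrarily close to $\f$ with the following properties.
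\begin{enumerate}[(i)]
\item The leaf space $X=M\q\g$ is an oriented, positively curved $q$-orbifold with an effective isometric action of a $d$-torus $T$. Moreover $X^T=\Sigma/\f$ and $\chi(X)=\chi_B(\f)$.
\item There are a compact orbifold $\mathcal{N}$ with an action of a torus $\mathbb{T}$, a dense connected subgroup $H\subset\mathbb{T}$, and a subtorus $K\subset\mathbb{T}$ with $\dim K=\dim H$. Both $H$ and $K$ act locally freely, $X\cong\mathcal{N}\q K$, and the algebra of $\f$-basic forms is isomorphic to that of the forms on $\mathcal{N}$ that are basic for the $H$-orbits.
\end{enumerate}
\end{theorem}

\section{Fixed point components of a 5-torus}

We start from \cite[Theorem C]{NW2}. The statement there does not include the case $h=3$ below; the weaker form is all we need.

\begin{theorem}[Nienhaus--Wulle]\label{thm:NW}
If a $3$-torus acts effectively and isometrically on a compact, oriented, positively curved orbifold, then each fixed point component is standard or has the cohomology ring of $\Sp^h\times\HP^j$, with $h\in\{2,3\}$ and $j\geq1$.
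\end{theorem}

This extends to almost effective actions of tori of rank at least three. Indeed, choose three independent weights at a fixed component $F$, and pass to the component through $F$ of the fixed set of the subtorus on which they vanish. We now remove the products at rank five. For manifolds this is \cite[Theorem A]{KWW}.

\begin{proposition}\label{prop:five}
If a torus $S$ of rank at least five acts almost effectively on an oriented, positively curved orbifold, then each fixed point component is standard.
\end{proposition}

\begin{proof}
Suppose that a component $F$ has the cohomology of $\Sp^h\times\HP^j$, with generators $u_F$ of degree $h$ and $x_F$ of degree $4$. Choose independent weights $\alpha,\beta$ at $F$. Let $Y$ be the component through $F$ of the fixed set of the subtorus on which both vanish, and let $T$ be a complementary $2$-torus. Theorem \ref{thm:NW} applies to $Y$ and to all components of fixed sets of subtori of $T$ in $Y$.

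By (E3) and Lemma \ref{lem:proj}(i), $Y$ is not standard. As $F$ has even codimension, $Y$ has the cohomology of $\Sp^h\times\HP^m$ with the same $h$. We claim that $H_T^*(Y)$ is free. This is clear for $h=2$. For $h=3$, the generator $u$ of degree three survives in the Serre spectral sequence because there is a fixed point. The only possible differential on the other generator is $d_2x=\ell u$ with $\ell\in\ft^*$. If $\ell\neq0$, then $H_T^*(Y)$ has rank at most two, although $\dim H^*(F)\geq4$. This proves the claim.

Let $\eta,\xi\in H_T^*(Y)$ lift the two generators. By (E1) they generate $H^*(F;\C)$ at a generic $v$. So, after rescaling and subtracting lower terms, we may assume that $\eta|_F=u_F$ and $\xi|_F=x_F$. Then $\eta^2=0$. For $h=3$ this is automatic, and for $h=2$ it holds because $H_T^4(Y)\to H_T^4(F)$ is injective. Hence each $H^*(Y^v;\C)$ is generated by $\eta$ and $\xi$ and is free over $\C[\eta]/(\eta^2)$. It follows that $\eta$ is nonzero and nilpotent on every component of $Y^v$, and that different components have different values of $\xi$.

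Let $Z$ be a component of the fixed set in $Y$ of a circle $T_\gamma$, where $\gamma\in\ft^*$. By Theorem \ref{thm:NW}, $b_2(Z)=0$ if $h=3$. If $h=2$, then $b_2(Z)\leq1$ and $\eta$ spans $H^2(Z)$. As $\eta$ vanishes at all fixed points, each class of $H_T^2(Z)$ takes the same value at all points of $Z^T$. We also have $H_T^4(Z)=H^4_{T/T_\gamma}(Z)+\ft^*\cdot H_T^2(Z)$. Therefore
\begin{equation}\label{eq:square}
\text{the values of $\xi$ at the points of $Z^T$ differ by multiples of $\gamma^2$.}
\end{equation}

Let $W_\alpha$ be the component of $Y^{T_\alpha}$ through $F$. The argument used for $Y$ shows that $W_\alpha$ has the cohomology of $\Sp^h\times\HP^{j'}$, with $j'>j$, and that $H_T^*(W_\alpha)$ is free. So $W_\alpha$ contains a fixed component $F_\alpha\neq F$. By \eqref{eq:square}, $\xi$ has the value $c\alpha^2$ on it, with $c\neq0$. Likewise there is a component $F_\beta$ with value $c'\beta^2\neq0$. Choose a complex zero $v\neq0$ of $c\alpha^2-c'\beta^2$. The distinct components $F_\alpha$ and $F_\beta$ of $Y^T$ lie in one component of $Y^v$, so $T_v$ is a circle $T_\gamma$. Now \eqref{eq:square} says that the rank two form $c\alpha^2-c'\beta^2$ is a multiple of $\gamma^2$, a contradiction.
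\end{proof}

\section{Large suborbifolds}

In this section $X=P\q G$ is a simply connected, positively curved $n$-orbifold with an action of $T$.

\subsection{The connectedness lemma}

Let $L\subset I_p$ be a closed abelian subgroup. Let $Q$ be the component of $P^L$ through $p$, and let $C$ be the identity component of the centralizer in $G$ of the projection of $L$. Then $T\times C$ preserves $Q$, and we set
$$X(L)=(G\times_CQ)\q G.$$
The natural map $X(L)\to X$ is a $T$-equivariant, totally geodesic immersion with tangent space $V_p^L$ at $p$. It need not be injective, so we need the lemmas of Frankel and Wilking \cite{W} for immersions. See \cite{FMR} for immersed submanifolds and \cite{NW2} for embedded suborbifolds.

\begin{lemma}\label{lem:conn}
Let $Y\to X$ and $Y'\to X$ be totally geodesic immersions of codimensions $k$ and $k'$.
\begin{enumerate}[(i)]
\item If $k+k'\leq n$, their images meet.
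\item If $2k<n$, then $Y\to X$ is an embedding and is $(n-2k+1)$-connected. In particular $Y$ is simply connected, and $H^i(X)\to H^i(Y)$ is bijective for $i\leq n-2k$ and injective for $i=n-2k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the immersions as $\iota\colon P_Y\to P$ and $\iota'\colon P_{Y'}\to P$, and fix an invariant bundle-like metric on $P$. Let $\Omega$ be the space of triples $(a,c,b)$, where $c$ is a path from $\iota(a)$ to $\iota'(b)$. A critical point of positive energy is a geodesic orthogonal to both images, hence to all the $G$-orbits it meets. Project it to the local quotients. The parallel fields orthogonal to it, and tangent to $Y$ and $Y'$ at its ends, form a space of dimension at least $n-k-k'+1$. The second variation is negative definite on this space. Horizontal lifts of the varied curves have the same energy, so the index in $\Omega$ is at least $n-k-k'+1$. Applied to a minimum, this gives (i).

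For (ii) take $Y'=Y$. By Morse theory, the pair $(\Omega,\Omega^\varepsilon)$ is $(n-2k)$-connected for each $\varepsilon>0$, where $\Omega^\varepsilon$ consists of the paths of energy at most $\varepsilon$. The Borel construction $\Omega_G$ is a homotopy fiber product of connected spaces over the simply connected space $P_G$. Since $G$ is connected, $\Omega$ is connected, and so is every $\Omega^\varepsilon$. The diagonal is open and closed in the compact set $\{(a,b):\iota(a)=\iota(b)\}$. If it were a proper subset, $\Omega^\varepsilon$ would be disconnected for small $\varepsilon$. Thus $\iota$ is an embedding. For small $\varepsilon$ the space $\Omega^\varepsilon$ now deforms into the constant paths, and $\pi_i(P,P_Y)\cong\pi_{i-1}(\Omega,P_Y)$ vanishes for $i\leq n-2k+1$. The same then holds for the Borel constructions.
\end{proof}

For $\sigma\in D_p$ we write $X(\sigma)$ for $X(L)$, where $L$ is the closed subgroup generated by $\sigma$. Its codimension $k$ is even. We call it \emph{large} in $X$ if $0<2k\leq n-4$. A suborbifold $Y\subset X$ is \emph{admissible} if there is a chain $X=Y_0\supset\dots\supset Y_j=Y$, with $j\geq0$, in which each term is large in the previous one. By Lemma \ref{lem:conn}, an admissible $Y\neq X$ is embedded, simply connected and of dimension at least six, and $H^i(X)\cong H^i(Y)$ for $i\leq4$.

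The next proof uses the reduction by a finite subgroup from \cite{KWW}.

\begin{lemma}\label{lem:base}
Suppose that $T$ acts almost effectively on $X$. If the kernel of an admissible $Y\subset X$ has dimension at least five, then $Y$ is standard.
\end{lemma}

\begin{proof}
We first check, along the chain, that $Y$ is the image of some $X(L)$. Suppose that this holds for $Y_i$, and that $Y_{i+1}=Y_i(\sigma)$ with $\sigma\in D_p$. After conjugating $L$ we may take $p$ as the base point of $X(L)$. As $D_p$ is central in $I_p$, the closed group $L_1$ generated by $L$ and $\sigma$ is abelian. The orbifold $X(L_1)$ maps into $Y_{i+1}$ and has the same dimension, so it maps onto it.

Now enlarge $L$ by the subtorus of $D_p$ lying over the kernel of $Y$. This changes neither $V_p^L$ nor the image. The map $X(L)\to Y$ is a covering, hence an isomorphism. We have $s=\dim L\geq5$, and $L^0$ acts almost effectively on $V_p$. Choose characters $\chi_1,\dots,\chi_s$ of $L$ that occur in $V_p\otimes\C$ and have independent differentials. Then $L'=\bigcap\ker\chi_i$ is finite and $L=L^0L'$. So $L^0$ acts almost effectively on $V_p^{L'}$, with fixed space $V_p^L$.

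The embedding $Y\to X$ factors through $X(L')$. Since $Y$ is simply connected, it lifts to an embedding into the universal cover of $X(L')$. The image of $L^0$ in $T$ lifts to an almost effective action on this cover, and $Y$ is one of its fixed point components. Proposition \ref{prop:five} applies.
\end{proof}

\subsection{Binary codes}

\begin{lemma}\label{lem:codes}
Consider a binary linear code of length $m$, dimension $\rho\geq1$ and minimal weight $w$.
\begin{enumerate}[(i)]
\item If $\rho\geq\log_2m+2$, then $2w\leq m-2$.
\item If $\rho\geq\min\{2m/5+6,\ 2m/7+86\}$, then $8w<2m+\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $m\geq\rho\geq4$. Take a subcode of dimension $\rho-3$ that vanishes in three coordinates. Averaging over its nonzero words, and using $2^{\rho-3}\geq m/2$, we get
$$2w\leq(m-3)\left(1+\frac{1}{2^{\rho-3}-1}\right)<m-1.$$

(ii) Assume that $8w\geq2m+\rho$. Suppose first that $\rho\geq2m/5+6$, so that $m\geq10$. Put $u=\lceil0.15m\rceil$. Then $\lfloor(w-1)/2\rfloor\geq0.15m-5/8$, so balls of radius $u-1$ around the codewords are disjoint. Let $h$ be the binary entropy function, so that $h(0.15)>0.6098$. By the usual estimate for binomial coefficients \cite[Chapter 10, Lemma 7]{MS},
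$$2^{m-\rho}\geq\binom{m}{u-1}\geq\frac18\binom{m}{u}\geq\frac{2^{0.6098m}}{8\sqrt{2m}}.$$
Since $\frac12\log_2(2m)\leq0.0098m+2.9$ for all $m$, this gives $\rho\leq0.4m+5.9$, a contradiction.

Suppose now that $\rho\geq2m/7+86$. We make explicit the linear programming bound of \cite{MRRW}, following the spectral proof of \cite{FT,NS}. Put $y=0.0496$ and $a=\lfloor ym\rfloor$, and let $B\subset\mathbb{F}_2^m$ be the ball of radius $a+18$ around $0$. Let $\lambda$ be the largest eigenvalue of the subgraph of the cube induced on $B$. On normalized radial functions, the adjacency operator is tridiagonal with off-diagonal entries $\sqrt{(i+1)(m-i)}$. For $a\leq i<a+18$ these are at least $m\sqrt{y(1-y)}$. Comparison with a path on $19$ vertices gives
$$\lambda\geq2\cos(\pi/20)\,m\sqrt{y(1-y)}>0.4288\,m>3m/7\geq m-2w+1.$$

Let $g_1,\dots,g_m\in\mathbb{F}_2^\rho$ be the columns of a generator matrix, and define an operator on functions on $\mathbb{F}_2^\rho$ by $(\mathsf{A}f)(z)=\sum_if(z+g_i)$. It has the eigenvalue $m$ on the constants, and its other eigenvalues are at most $m-2w$. Take a nonnegative eigenvector on $B$ for $\lambda$, extend it by zero, and sum it over the fibers of the map $\mathbb{F}_2^m\to\mathbb{F}_2^\rho$, $e_i\mapsto g_i$. The result is a nonzero $f\geq0$ with $\mathsf{A}f\geq\lambda f$, supported on at most $|B|$ points. By the Cauchy--Schwarz inequality,
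$$\lambda\|f\|^2\leq\langle\mathsf{A}f,f\rangle\leq(m-2w)\|f\|^2+2w\,2^{-\rho}\Big(\sum f\Big)^2\leq\big(m-2w+2w\,2^{-\rho}|B|\big)\|f\|^2.$$
Hence $2^\rho\leq2w|B|\leq m|B|$, where the last step uses (i). Finally, $|B|\leq19^{a+18}(20/19)^m$ and $\log_2m\leq0.001m+9.1$. Therefore
$$\rho\leq\log_2m+0.2847m+76.5\leq0.2857m+85.6<2m/7+86,$$
again a contradiction.
\end{proof}

\begin{corollary}\label{cor:large}
Let $S\subset T$ be a subtorus that acts on $X$ with rank $\rho\geq\log_2n+1$, and let $W$ be a component of $X^S$. Then $W$ is contained in a large suborbifold of $X$. If $\rho\geq\min\{n/5+6,\ n/7+86\}$, its codimension $k$ can be taken to satisfy $4k<n+\rho$.
\end{corollary}

\begin{proof}
Take $p$ over $W$ and let $m=\lfloor n/2\rfloor$. The subtorus of $D_p$ lying over $S$ acts on $V_p$ through a $\rho$-dimensional subtorus of a maximal torus of $\mathrm{SO}(V_p)$. The elements of order at most two in it form a code of length $m$ and dimension $\rho$. A word of minimal weight $w$ is the image of some $\sigma\in D_p$, and $X(\sigma)$ has codimension $k=2w$. Lemma \ref{lem:codes} gives the estimates on $k$. Both $W$ and $X(\sigma)$ are totally geodesic, and the tangent space of $W$ at $p$ lies in $V_p^\sigma$. So $W\subset X(\sigma)$.
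\end{proof}

\section{Orbifolds with logarithmic symmetry rank}

\begin{theorem}\label{thm:structure}
Let $X$ be a simply connected, positively curved $n$-orbifold with an almost effective action of a torus $T$ of rank $d\geq\log_2n+7$. Put $\rho=d$ if $n$ is even and $\rho=d-1$ if $n$ is odd. Then $H^*(X)$ has a graded subalgebra $A$, isomorphic to the cohomology of $\Sp^n$, $\CP^{n/2}$ or $\HP^{n/4}$ and equal to $H^*(X)$ in degrees at most four, with the following properties.
\begin{enumerate}[(i)]
\item If $n$ is even, then $\chi(X)=\dim H^*(X^T)=\dim A$. If $n$ is odd, then $X^S$ is connected or empty for every subtorus $S$.
\item If $A\neq H^*(X)$, then the least $j$ with $A^j\neq H^j(X)$ satisfies $2j\leq n-\rho+4$.
\end{enumerate}
\end{theorem}

We keep these hypotheses until Section \ref{sec:pi1}. By Lemma \ref{lem:berger} they force $n\geq23$ and $d\geq12$. So Proposition \ref{prop:five} shows that all components of $X^S$ are standard when $S$ has corank at most four in $T$.

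\subsection{Joining the smallest orbits}

\begin{lemma}\label{lem:capture}
If $S$ has corank at most two, each component $W$ of $X^S$ lies in a standard admissible suborbifold.
\end{lemma}

\begin{proof}
Take an admissible $Y\supset W$ of least dimension. If its kernel had dimension at most four, then $S$ would act on $Y$ with rank at least $d-6\geq\log_2n+1$, and Corollary \ref{cor:large} would give a smaller one. So Lemma \ref{lem:base} applies.
\end{proof}

\begin{lemma}\label{lem:link}
If $n$ is even, any two fixed points lie in one component of $X^S$ for some $S$ of corank at most one. If $n$ is odd, $X^S$ is connected or empty for every subtorus $S$.
\end{lemma}

\begin{proof}
Call a point \emph{minimal} if it is fixed, for $n$ even, or if its orbit has dimension at most one, for $n$ odd. Call two minimal points \emph{linked}, written $x\sim y$, if they lie in one component of $X^S$ for some $S$ of corank at most two.

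\emph{Step 1.} Suppose that minimal points $x,y$ lie in an oriented, standard, $T$-invariant suborbifold $Y$ of even codimension. We claim that they lie in one component of $Y^S$, where $S=(T_x\cap T_y)^0$ if $n$ is odd, and $S$ has corank at most one if $n$ is even.

For $n$ odd, $Y^S$ is an odd-dimensional cohomology sphere by (E3), so it is connected. For $n$ even we may assume that $x$ and $y$ lie in different components of $Y^T$. If $Y$ is a cohomology sphere, take any weight $\alpha$ of $Y$ at $x$. Then $Y^{T_\alpha}$ is a cohomology sphere of positive dimension. If $Y$ is projective, then by Lemma \ref{lem:proj}(ii) some weight $\alpha$ divides the difference of the values of $\xi$ at $x$ and $y$. By Lemma \ref{lem:proj}(i) we can take $S=T_\alpha$.

\emph{Step 2.} The relation $\sim$ is transitive. Indeed, if $x\sim y\sim z$, the three points lie in one component of the fixed set of a subtorus of corank at most four. This component is standard, so Step 1 applies.

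\emph{Step 3.} We show, by induction on $\dim Y$, that any two minimal points $x,y$ of an admissible $Y$ are linked. If the kernel of $Y$ has dimension at least five, use Lemma \ref{lem:base} and Step 1. Otherwise $T_x^0$ and $T_y^0$ act on $Y$ with rank at least $d-5$. By Corollary \ref{cor:large} there are large suborbifolds $Y_x\ni x$ and $Y_y\ni y$ of $Y$, and they meet by Lemma \ref{lem:conn}(i). The components of $Y_x\cap Y_y$ are totally geodesic and $T$-invariant. By Lemma \ref{lem:berger}, the intersection contains a point $z$ whose orbit has dimension at most one.

If $n$ is odd, then $x\sim z\sim y$ by induction. If $n$ is even, let $W$ be the component of $X^{T_z^0}$ through $z$. The components through $z$ of the fixed sets of $T_z^0$ in $Y_x$ and in $Y_y$ are even-dimensional and lie in $W$. So they contain fixed points $x'$ and $y'$ of $T$, and $x\sim x'\sim y'\sim y$.

Taking $Y=X$, we see that any two minimal points lie in a standard component of the fixed set of a subtorus, and so Step 1 applies to them. For $n$ even this is the assertion. For $n$ odd, each component of $X^S$ contains a minimal point. If $x,y$ are two such points, then $S\subset(T_x\cap T_y)^0$, so they lie in the same component of $X^S$.
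\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}(i)}\label{sec:count}

By Lemmas \ref{lem:berger} and \ref{lem:capture} there are standard admissible suborbifolds. They have dimension at least six and the same cohomology as $X$ in degrees at most four. So either all of them are cohomology spheres, or all are projective and generated by the restriction of one class $x\in H^e(X)$, with $e\in\{2,4\}$. In the first case we put $A=H^0(X)\oplus H^n(X)$. This covers odd $n$, where (i) is Lemma \ref{lem:link}.

Let $n$ be even. The components $F_0,\dots,F_l$ of $X^T$ are standard and even-dimensional, so $\chi(X)=\sum m_i$, where $m_i=\dim H^*(F_i)$. By Lemma \ref{lem:link}, any three of them lie in one component of the fixed set of a subtorus of corank at most two. By Lemma \ref{lem:capture}, they then lie in one standard admissible suborbifold. For a weight $\alpha$ at $F_0$, let $W_\alpha$ be the component of $X^{T_\alpha}$ through $F_0$.

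In the spherical case, (E3) shows that any three or fewer of the $m_i$ add up to at most two. Moreover $W_\alpha$ is standard of positive even dimension, so its Euler characteristic is at least two. Hence $\sum m_i=2$.

In the projective case, $x$ lifts to some $\xi\in H_T^e(X)$, because $H^1(X)=H^3(X)=0$. Let $a_i$ be its value on $F_i$. Apply Lemma \ref{lem:proj} in a standard admissible suborbifold containing $F_0$ and $F_i$, and likewise for the other pairs. We obtain the following.
\begin{enumerate}[(a)]
\item The $a_i$ are distinct, and $\xi$ generates each $H^*(F_i;\C)$ at a generic $v$. In particular $(\xi-a_0)^{m_0-1}|_{F_0}=c[F_0]$ with $c\neq0$.
\item Up to constants, $c$ and each $a_0-a_i$ with $i\neq0$ are products of weights at $F_0$.
\item A weight $\alpha$ at $F_0$ divides $a_0-a_i$ if and only if $F_i\subset W_\alpha$.
\end{enumerate}

Define $\Delta(X)$ and $E(X)$ as in Lemma \ref{lem:proj}. Fix a weight $\alpha$ at $F_0$ and a standard admissible $Y\supset W_\alpha$. Then $\alpha$ has the same multiplicity in $E(X)$ as in $E(Y)$. By (c) and Lemma \ref{lem:proj}(i), only $c$ and the fixed components inside $W_\alpha$ contribute to its multiplicity in $\Delta(X)$ and in $\Delta(Y)$. So these two multiplicities agree as well. Since $\Delta(Y)/E(Y)$ is constant, and since (b) leaves no other irreducible factors,
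\begin{equation}\label{eq:delta}
\Delta(X)/E(X)\ \text{ is a nonzero constant.}
\end{equation}
By (E2), the integral over $X$ of the class $\omega$ in \eqref{eq:omega} is a nonzero constant. Thus $\omega$ has degree $n$, and its image in $H^n(X)$ is nonzero. This image is $x^m$, with $m+1=\sum m_i$. The subalgebra $A$ generated by $x$ has the required properties.\qed

\subsection{Proof of Theorem \ref{thm:structure}(ii)}\label{sec:gap}

By Lemma \ref{lem:berger}, some subtorus of rank $\rho$ has a fixed point $x_0$. The action of $T$ has finitely many isotropy algebras. So this subtorus contains a subtorus $T'$ of rank $r=\rho-4$ whose Lie algebra meets trivially all isotropy algebras of dimension at most four.

Let $S\subset T'$ be a nontrivial subtorus and $W$ a component of $X^S$. The kernel of $W$ has as Lie algebra the isotropy algebra of a generic point of $W$, and it contains $S$. So it has dimension at least five, and $W$ is standard by Proposition \ref{prop:five}. We deduce that
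\begin{equation}\label{eq:free}
H_{T'}^*(X^S)\ \text{ is free of rank }\dim A.
\end{equation}
Indeed, for $n$ even, $X^S$ has only even cohomology and $\chi(X^S)=\chi(X)=\dim A$. For $n$ odd, $X^S$ is connected and contains $x_0$, so (E3) applies.

Choose subtori $1=T_0\subset T_1\subset\dots\subset T_r=T'$ with $\dim T_i=i$. A basis of $A$ lifts to $H^*_{T'}(X)$: take $1,\xi,\dots,\xi^m$ in the projective case, and $1$ and the equivariant Thom class of $x_0$ in the spherical case. Let $A_i\subset H_{T_i}^*(X)$ be the $H^*(BT_i)$-submodule spanned by these lifts, and put $K_i=H_{T_i}^*(X)/A_i$. By degrees, the matrix of the pairing $\int_X ab$ on the lifts is anti-triangular with nonzero constants on the anti-diagonal. So $A_i$ is a free direct summand of rank $\dim A$. By (E1) and \eqref{eq:free}, the localization of $K_r$ vanishes at every nonzero point of the complexified Lie algebra of $T'$. Being finitely generated, $K_r$ is therefore finite-dimensional.

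We now descend one circle at a time, as in the classical estimates for almost free torus actions (see \cite{AP}). Let $t\in H^2(BT_i)$ be the Euler class of the circle bundle $X_{T_{i-1}}\to X_{T_i}$. Its Gysin sequence contains the exact sequence $0\to A_i\xrightarrow{t}A_i\to A_{i-1}\to0$. The quotient is an exact sequence
$$\cdots\to K_i^{s-2}\xrightarrow{\ t\ }K_i^s\to K_{i-1}^s\to K_i^{s-1}\xrightarrow{\ t\ }K_i^{s+1}\to\cdots.$$
If $K_i=0$, then $K_{i-1}=0$. If $K_i\neq0$ has lowest degree $j$ and highest degree $b$, then $K_{i-1}$ has lowest degree $j$ and highest degree $b+1$. Hence, if $K_0=H^*(X)/A$ is nonzero, its highest and lowest degrees differ by at least $r$. By Poincar\'e duality these degrees are $n-j$ and $j$. So $n-2j\geq\rho-4$.\qed

\subsection{The fundamental group}\label{sec:pi1}

\begin{corollary}\label{cor:general}
Let $X$ be an oriented, positively curved $n$-orbifold with an almost effective action of a torus $T$ of rank $d\geq\log_2n+7$. Let $\Gamma$ be the deck group of $\widetilde X$, and let $A\subset H^*(\widetilde X)$ be given by Theorem \ref{thm:structure}. Then $A^\Gamma$ is the cohomology ring of $\Sp^n$, $\CP^{n/2}$ or $\HP^{n/4}$. If $n$ is even, then $\chi(X)=\dim H^*(X^T)=\dim A^\Gamma$. If $n$ is odd, then $X^T$ is empty or a connected cohomology sphere.
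\end{corollary}

\begin{proof}
The group $\Gamma$ preserves the orientation, and in the projective case it acts on the generator $x$ by signs. So $A^\Gamma=A$ unless $\gamma^*x=-x$ for some $\gamma\in\Gamma$. If this happens with $\deg x=2$, then $n/2$ is even and $A^\Gamma$ is the cohomology of $\HP^{n/4}$.

We show that it does not happen with $\deg x=4$, using the notation of Section \ref{sec:count} for $\widetilde X$. We have $\sum m_i=n/4+1\geq4$. Choose three fixed components other than $F_0$, or all of them if there are fewer, and include $\gamma F_0$ if $\gamma F_0\neq F_0$. By Lemma \ref{lem:link} they lie, together with $F_0$, in one component $Z$ of $\widetilde X^S$, where $S$ has corank at most three.

If $l\geq1$, let $F_1$ be one of the chosen components. One of the two linear factors of $a_0-a_1$ vanishes on the Lie algebra $\mathfrak{s}$ of $S$. Lowering the rank of $S$ by at most one, and enlarging $Z$ accordingly, we arrange that both do. If $l=0$, we take $S=T_\alpha$ for a weight $\alpha$. In either case $Z$ is standard and $\gamma$-invariant, and $b=\dim H^*(Z)=\sum_{F_i\subset Z}m_i\geq4$.

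The weights tangent to $Z$ at $F_0$ are the factors of $E(\widetilde X)$ that vanish on $\mathfrak{s}$. For each $F_i\subset Z$ with $i\neq0$, at least one factor of $a_0-a_i$ vanishes on $\mathfrak{s}$. Since $\dim F_0\geq2(m_0-1)$, equation \eqref{eq:delta} and the choice of $S$ give $\dim Z>2(b-1)$. So $Z$ has the cohomology of $\HP^{b-1}$. By (a), $\xi|_Z$ is not a constant in $R$, so $x|_Z$ is a generator. The quotient $Z/\langle\gamma\rangle$ thus has dimension at least $12$, with $b_2=b_4=0$ and $b_8=1$. But it is a fixed point component of $S$ in the oriented orbifold $\widetilde X/\langle\gamma\rangle$. This contradicts Proposition \ref{prop:five}.

Finally, $X^T=\widetilde X^T/\Gamma$. For $n$ odd, the claim follows from Theorem \ref{thm:structure}(i) and Proposition \ref{prop:five}. For $n$ even, average to obtain a $\Gamma$-equivariant linear lift $A\to H_T^*(\widetilde X)$. Over the fraction field of $R$, it induces a $\Gamma$-equivariant map from $A$ to $H^*(\widetilde X^T)$. This map is injective, by (E1) and the pairing of Section \ref{sec:gap}, so it is bijective by Theorem \ref{thm:structure}(i). Taking invariants gives $\dim H^*(X^T)=\dim A^\Gamma$, and this cohomology lies in even degrees.
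\end{proof}

\section{Orbifolds with linear symmetry rank}

\subsection{Proof of Theorem \ref{thmB}}

Let a torus $T$ of rank $d\geq\min\{n/5+11,\ n/7+91\}$ act almost effectively on $X$. Since $d\leq(n+1)/2$, we have $n\geq35$, and so $d-4\geq\log_2n+7$. By Corollary \ref{cor:general} it suffices to show that $\widetilde X$ is standard. So we assume that $X$ is simply connected, and we prove by induction on the dimension that every admissible $Y\subset X$ is standard.

If the kernel of $Y$ has dimension at least five, this is Lemma \ref{lem:base}. Otherwise a complement of the kernel acts almost effectively on $Y$, with rank at least $d-4$. Put $n'=\dim Y$. Theorem \ref{thm:structure} applies to $Y$ and gives a subalgebra $A\subset H^*(Y)$ and a number
$$\rho\geq d-5\geq\min\{n'/5+6,\ n'/7+86\}.$$
By Lemma \ref{lem:berger}, some subtorus acting on $Y$ with rank $\rho$ has a fixed point. Corollary \ref{cor:large} then gives a large $N\subset Y$ whose codimension $k$ satisfies $4k<n'+\rho$.

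By induction $N$ is standard. It has dimension at least six, and its cohomology agrees with $A$ in degrees at most four. Hence $b_i(N)=\dim A^i$ for all $i<\dim N$. By Lemma \ref{lem:conn}(ii), $H^i(Y)$ injects into $H^i(N)$ for $i\leq n'-2k+1$, and these degrees are less than $\dim N$. So $H^i(Y)=A^i$ in this range. If $A\neq H^*(Y)$, Theorem \ref{thm:structure}(ii) gives
$$2(n'-2k+2)\leq n'-\rho+4,$$
that is, $4k\geq n'+\rho$. This contradicts the choice of $N$. Thus $Y$ is standard.\qed

\begin{remark}\label{rem:limit}
The slope $1/7$ comes only from Lemma \ref{lem:codes}(ii), so better bounds for codes would lower it. They cannot make it arbitrarily small. By the Gilbert--Varshamov bound \cite{MS}, there are arbitrarily long linear codes with $\rho\geq0.15m$ and $w\geq0.27m$, which have subcodes violating $8w<2m+\rho$ in every dimension $\rho\leq0.15m$. Every code arises from a linear torus action on $\Sp^{2m}$. So a slope below $0.075$ needs a different argument.
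\end{remark}

\section{Basic cohomology and closed leaves}

\subsection{Proof of Theorem \ref{thmA}}

Take $\g$ and $X=M\q\g$ as in Theorem \ref{thm:deform}. By Theorem \ref{thmB}, $X$ is standard. It remains to show that $H_B^*(\f)\cong H^*(X)$. Basic Betti numbers are known to be preserved when $\f$ is equivariantly formal \cite{CT2}, but here the information is on the side of $X$, so we argue directly.

Let $B$ be the differential algebra of $\mathbb{T}$-invariant forms on $\mathcal{N}$. Let $B_H$ and $B_K$ be the subalgebras of those that are basic for the orbits of $H$ and of $K$. By density, every $H$-basic form is $\mathbb{T}$-invariant, so $H^*(B_H)=H_B^*(\f)$. By averaging, $H^*(B_K)=H^*(X)$. Both have vanishing first cohomology, the former by Hebda's theorem that positive transverse Ricci curvature implies $H_B^1(\f)=0$ \cite{He}.

Let $J$ be $H$ or $K$, and let $s=\dim J$. A $\mathbb{T}$-invariant connection for the $J$-action gives
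$$B=B_J\otimes\Lambda(\theta_1,\dots,\theta_s),\qquad d\theta_i\in B_J^2.$$
Since $H^1(B_J)=0$, the linear map $\theta_i\mapsto[d\theta_i]\in H^2(B_J)$ has a kernel of dimension $b=\dim H^1(B)$. After changing the basis and adding basic $1$-forms, we may assume that $\theta_1,\dots,\theta_b$ are closed. Put $B_J'=B_J\otimes\Lambda(\theta_{b+1},\dots,\theta_s)$. Then $H^1(B_J')=0$ and $H^*(B)=H^*(B_J')\otimes\Lambda(\theta_1,\dots,\theta_b)$. So $H^*(B_J')$ is the quotient of $H^*(B)$ by the ideal generated by $H^1(B)$. In particular,
$$H^*(B_H')\cong H^*(B_K')$$
as graded algebras.

Now $s-b\leq b_2(X)\leq1$. If $s=b$, we are done. If $s-b=1$, then $X$ has the cohomology of $\CP^{q/2}$, and the Gysin sequence shows that $B_K'$ has the cohomology of $\Sp^{q+1}$. The same then holds for $B_H'$. By its Gysin sequence, multiplication by $[d\theta_s]$ is an isomorphism $H_B^i(\f)\to H_B^{i+2}(\f)$ for $0\leq i\leq q-2$. As $H_B^1(\f)=0$, the ring $H_B^*(\f)$ is that of $\CP^{q/2}$.\qed

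\subsection{Proof of Theorem \ref{thmC}}

By Theorem \ref{thm:deform}(i), the orbifold $X=M\q\g$ satisfies the hypotheses of Corollary \ref{cor:general}, with $\chi(X)=\chi_B(\f)$ and $X^T=\Sigma/\f$. Both assertions follow from that corollary.\qed

\end{document}
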